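\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ur}{{\operatorname{ur}}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cores}{\operatorname{cor}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}

\numberwithin{equation}{section}

\begin{document}

\title[Unramified cohomology in rationally connected families]
{Unramified cohomology in families \\ of rationally connected fourfolds}
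\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a smooth projective family of unirational complex fourfolds
in which the integral Hodge conjecture in degree four
holds on a dense set of fibres and fails on the very general fibre.
Hence the third unramified cohomology is not a deformation invariant
of rationally connected varieties.
The dimension is the smallest possible,
and the Hodge structure of the fibres does not vary.
In dimension six we obtain a family in which the very general fibre
violates the conjecture and a dense set of fibres is rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\C$,
and let $Z^{2i}(X)$ be the group of integral Hodge classes in $H^{2i}(X,\Z)$
modulo the classes of algebraic cycles.
The \emph{integral Hodge conjecture} in degree $2i$ for $X$
is the assertion that $Z^{2i}(X)=0$.
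If $X$ is rationally connected,
a theorem of Colliot-Th\'el\`ene and Voisin \cite{CTV}
identifies $Z^4(X)$ with the unramified cohomology group
$H^3_\ur(X)=H^3_\ur(X,\Q/\Z(2))$ (see \S\ref{sect:unram}).

\subsection{Deformations of rationally connected varieties}

The groups $H^2_\ur(X)$, $Z^4(X)$ and $Z^{2n-2}(X)$, where $n=\dim X$,
are stable birational invariants and vanish for rational varieties.
Two of them are known to be constant
in smooth projective families of rationally connected varieties.
The group $H^2_\ur(X)=\Br(X)$ used by Artin and Mumford \cite{AM}
is then the torsion of $H^3(X,\Z)$,
and for $Z^{2n-2}(X)$ we refer to \cite{SV,V2}.
This leaves the following question.

\begin{problem}\label{prob:main}
Is $Z^4(X)\cong H^3_\ur(X)$ a deformation invariant
of smooth projective rationally connected varieties?
\end{problem}

In dimension at most three the group is zero, by Voisin \cite{V1}.
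It can be non-zero for unirational varieties,
as was shown by Colliot-Th\'el\`ene and Ojanguren \cite{CTO} in dimension six
and by Schreieder \cite{Sch} in every dimension $\geq 4$.
Outside the rationally connected case,
algebraicity of an integral Hodge class is known to vary in families.
This happens for Koll\'ar's hypersurfaces \cite{BCC,SV},
and for the products of an Enriques surface and an elliptic curve
studied by Benoist and Ottem \cite{BO}.
To our knowledge Problem \ref{prob:main} has remained open.
We answer it in the negative, in all the remaining dimensions.

\begin{theorem}[Theorem \ref{thm:family}]\label{thm:intro1}
For every $n\geq 4$ there is a smooth projective family $\cX\to S$
of unirational $n$-folds over a smooth connected complex variety
with the following properties.
\begin{enumerate}
\item
$Z^4(X_s)\cong H^3_\ur(X_s)\cong(\Z/2)^2$ for very general $s\in S(\C)$.
\item
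$Z^4(X_s)=H^3_\ur(X_s)=0$ for all $s$ in a subset of $S(\C)$
which is dense in the Euclidean topology.
\item
$h^{p,q}(X_s)=0$ for all $s$ and all $p\neq q$.
\end{enumerate}
\end{theorem}

By (3), every integral class of degree four is a Hodge class on every fibre.
Thus the jump is not caused by a Hodge locus of the family.
It also follows that the variational form of the integral Hodge conjecture
fails for rationally connected fourfolds.

\subsection{An explicit computation of $H^3_\ur$}

The fourfolds are conic bundles.
For $a,b,t\in\C\setminus\{0,1\}$, let $X_{a,b,t}$ be
a smooth projective model of the hypersurface in $\A^5$ given by
\begin{equation}\label{eq:X}
u_0^2-xu_1^2=(z^2-d)(z^2-td),
\end{equation}
where $d=x(x-1)(x-a)\,y(y-1)(y-b)$.
Let $E_a$ and $E_b$ be the Legendre elliptic curves with parameters $a$ and $b$,
and let $C\to E_a$ be the \'etale double cover defined by $\sqrt{x}$.
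Parts (1) and (2) of Theorem \ref{thm:intro1} are deduced from the following formula.

\begin{theorem}[Theorem \ref{thm:formula}]\label{thm:intro2}
There is a surjective homomorphism
\[
\ker\bigl(\Br(E_a\times E_b)\to\Br(C\times E_b)\bigr)
\longrightarrow H^3_\ur(X_{a,b,t}).
\]
It is bijective if $t$ is transcendental over $\Q(a,b)$.
\end{theorem}

The group on the left depends on the isogenies between $E_a$ and $E_b$.
On the other hand, the transcendental cohomology of $E_a\times E_b$
does not occur in the rational cohomology of a well chosen model of \eqref{eq:X}.

\subsection{Families with rational fibres}

Hassett, Pirutka and Tschinkel \cite{HPT} proved that
rationality is not a deformation invariant.
Their obstruction is a Brauer class on the resolution of a singular degeneration.
In dimension six, the obstruction can be carried by the smooth fibres themselves.

\begin{theorem}[Theorem \ref{thm:sixfold}]\label{thm:intro3}
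There is a smooth projective family of unirational sixfolds
over a smooth connected complex variety such that
the rational fibres are dense in the Euclidean topology,
and the very general fibre violates the integral Hodge conjecture in degree four.
\end{theorem}

\subsection{A remark on the methods}

Several ingredients come from earlier work.
Producing an unramified class by killing a sum of two symbols
with separated ramification is the method of \cite{AM,CTO}.
Proving that the class survives by specializing to a quadric bundle with a section
is an idea of Schreieder \cite{Sch}.
Cup products with classes coming from elliptic curves
were used against the integral Hodge conjecture in \cite{BO,CT2,Di},
for varieties that are not rationally connected.
Here such a cup product appears as a residue along a Kummer surface,
and we control it by a theorem of Skorobogatov and Zarhin \cite{SZ}.

\subsection*{Organization of the paper}
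In \S\ref{sect:prelim} we collect the results that we quote.
\S\ref{sect:kummer} determines a subgroup of the Brauer group of a Kummer surface,
and \S\ref{sect:conic} relates it to the unramified cohomology of \eqref{eq:X}.
The vanishing on special fibres rests on Proposition \ref{prop:surj}.
In \S\ref{sect:model} we find a model whose cohomology is of Tate type.
The three theorems above are assembled in \S\ref{sect:main}.
The appendix \S\ref{sect:appendix} contains a lemma
on quotients by commuting involutions.

\subsection*{Notations and conventions}
All fields contain $\overline{\Q}$.
For a field $M$ we use the following notations.
\begin{itemize}
\item
$H^i(M)$ is the Galois cohomology of $M$ with coefficients in $\Z/2$.
We identify $H^2(M)$ with $\Br(M)[2]$.
\item
$(h_1,\dots,h_i)\in H^i(M)$ is the cup product of
the square classes of $h_1,\dots,h_i\in M^\times$.
\item
For a discrete valuation $\nu$ of $M$,
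we write $\kappa(\nu)$ for the residue field and $\partial_\nu$ for the residue map.
If $\alpha$ is a class that extends to the valuation ring,
$\alpha(\nu)$ is its restriction to $\kappa(\nu)$.
\end{itemize}
Further conventions:
\begin{itemize}
\item
A valuation of a function field over $\C$ means
a discrete valuation of rank one which is trivial on $\C$.
\item
A Hodge structure is \emph{of Tate type} if $H^{p,q}=0$ for $p\neq q$.
\end{itemize}

\section{Preliminaries}\label{sect:prelim}

\subsection{Residues}

We use the following standard properties (see \cite{GS,Ro}).
\begin{itemize}
\item[(R1)]
If $\alpha\in H^i(M)$ extends to the valuation ring of $\nu$,
then $\partial_\nu(\alpha\cup(h))=\nu(h)\,\alpha(\nu)$.
\item[(R2)]
If $\nu'$ extends $\nu$ with ramification index $e$, then
$\partial_{\nu'}\circ\res=e\cdot\res\circ\,\partial_\nu$.
For a finite extension we have
$\partial_\nu\circ\cores=\sum_{\nu'\mid\nu}\cores\circ\,\partial_{\nu'}$.
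\item[(R3)]
On a smooth variety the residue maps form a complex.
That is, at each point of codimension two
the residues of the residues of a class add up to zero.
\item[(R4)]
For a class in $H^i(M(z))$, the corestrictions to $M$
of its residues at the closed points of $\P^1_M$ add up to zero.
If the residues at all closed points of $\A^1_M$ vanish,
then the class comes from $H^i(M)$.
\end{itemize}

\subsection{Unramified cohomology}\label{sect:unram}

Let $M$ be a function field over $\C$.
The group $H^i_\ur(M)$ consists of the classes in $H^i(M,\Q/\Z(i-1))$
whose residues at all valuations vanish.
For $X$ smooth, projective and connected we put $H^i_\ur(X):=H^i_\ur(\C(X))$.
These groups are stable birational invariants,
they vanish for $i>0$ if $X$ is rational,
and $H^2_\ur(X)=\Br(X)$ (see \cite{CT1}).
By the Merkurjev--Suslin theorem,
$H^3(M)$ is the $2$-torsion subgroup of $H^3(M,\Q/\Z(2))$.

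\begin{theorem}[Colliot-Th\'el\`ene, Voisin]\label{thm:CTV}
If $X$ is a smooth projective rationally connected complex variety,
then $H^3_\ur(X)\cong Z^4(X)$.
\end{theorem}
\begin{proof}
This is a special case of \cite[Th\'eor\`eme 3.9]{CTV}.
\end{proof}

\subsection{Quadrics and Kummer surfaces}

\begin{theorem}\label{thm:quadrics}
Let $M$ be a field, and let $Q$ be a smooth conic over $M$ with class $\alpha\in H^2(M)$.
\begin{enumerate}
\item \textup{(Witt)}
The kernel of $\Br(M)\to\Br(M(Q))$ is $\{0,\alpha\}$.
\item \textup{(Suslin)}
A class in $H^3(M(Q),\Q/\Z(2))$ whose residues at all closed points of $Q$ vanish
comes from $H^3(M,\Q/\Z(2))$.
\item \textup{(Arason)}
Let $Q'$ be the quadric defined by the form $\langle 1,-p,-q,pq,-r\rangle$,
where $p,q,r\in M^\times$.
The kernel of $H^3(M)\to H^3(M(Q'))$ is $\{0,(p,q,r)\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[\S 5.4]{GS} for (1), \cite[Theorem 5 and Appendix A]{KRS} for (2),
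and \cite[Satz 5.6]{Ar} for (3).
\end{proof}

\begin{theorem}[Skorobogatov, Zarhin]\label{thm:SZ}
Let $A$ be a complex abelian surface and let $D$ be its Kummer surface.
The inclusion $\C(D)\subset\C(A)$ induces an isomorphism $\Br(D)\cong\Br(A)$.
\end{theorem}
\begin{proof}
See \cite[Proposition 1.3]{SZ}.
\end{proof}

\section{Brauer classes on a Kummer surface}\label{sect:kummer}

\begin{setting}\label{set:kummer}
Fix $a,b\in\C\setminus\{0,1\}$, and put
\begin{gather*}
f:=x(x-1)(x-a),\qquad g:=y(y-1)(y-b),\qquad d:=fg,\\
K_0:=\C(x,y),\qquad L:=K_0(\sqrt d).
\end{gather*}
Let $E_a$, $E_b$ and $C$ be the smooth projective curves with function fields
$\C(x,\sqrt f)$, $\C(y,\sqrt g)$ and $\C(\sqrt x,\sqrt f)$.
The cover $C\to E_a$ is \'etale, so all three curves have genus one.
Let $D$ be the Kummer surface of $E_a\times E_b$. Its function field is $L$.
We define
\[
N:=\ker\bigl(\Br(D)\to\Br(L(\sqrt x))\bigr).
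\]
\end{setting}

\subsection{Ramification along the boundary}

The surface $D$ is the minimal resolution of
the double cover of $\P^1\times\P^1$ branched along the eight lines
$x=c$ and $y=e$, where $c\in\{0,1,a,\infty\}$ and $e\in\{0,1,b,\infty\}$.
Denote by $V_c$ and $H_e$ the strict transforms of the ramification curves.
They are projective lines with coordinates $y$ and $x$, respectively,
and are pairwise disjoint.
The exceptional curve $\ell_{ce}\cong\P^1$ over $(c,e)$
meets each of $V_c$ and $H_e$ transversally in one point.
The complement of these $24$ curves is
\[
D^\circ=\{(x,y,z)\in\A^3\mid z^2=d\neq 0\}.
\]
Let $N^\circ\subset H^2(L)$ be the group of classes which are split by $L(\sqrt x)$
and have zero residue along every curve in $D^\circ$.

\begin{lemma}\label{lem:boundary}
The subgroup $N$ has index two in $N^\circ$,
and the other coset contains $(x,\sqrt d)$.
Moreover, $N$ is the kernel of $\cores_{L/K_0}:N^\circ\to H^2(K_0)$.
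\end{lemma}
\begin{proof}
Let $\gamma\in N^\circ$, and write $\gamma=(x,h)$ with $h\in L^\times$.
In the completion of $L$ along $V_1$ or $V_a$, the function $x$ is a square.
In the completion along $V_0$ or $V_\infty$, the function $(x-1)(x-a)$ is a square,
so $x$ has the same square class as the unit $g$.
Along $H_e$ the function $x$ is a unit. Hence (R1) gives
\[
\partial_{V_1}\gamma=\partial_{V_a}\gamma=0,\qquad
\partial_{V_0}\gamma,\ \partial_{V_\infty}\gamma\in\{0,(g)\},\qquad
\partial_{H_e}\gamma\in\{0,(x)\}.
\]

By (R3), the square class $\partial_{\ell_{ce}}\gamma$
can have odd order only at the two points where $\ell_{ce}$ meets $V_c$ and $H_e$.
The number of points of odd order is even.
Applying (R3) at these two points, we see that
$\partial_{V_c}\gamma$ has odd order at $y=e$
if and only if $\partial_{H_e}\gamma$ has odd order at $x=c$.
Now $g$ has odd order at all four values of $e$, and $x$ has odd order at $c=0,\infty$.
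So the six residues along $V_0$, $V_\infty$ and the curves $H_e$
are either all zero or all non-zero.
If they are zero, then $\partial_{\ell_{ce}}\gamma$ has even order everywhere on $\P^1$,
and is therefore trivial. In this case $\gamma\in N$.
Thus $N$ is the kernel of $\partial_{H_0}:N^\circ\to\{0,(x)\}$,
and has index at most two.

By (R2), corestriction maps $N$ into $H^2_\ur(K_0)=0$.
The class $(x,\sqrt d)$ lies in $N^\circ$, and its corestriction is $(x,d)$.
This is non-zero, since its residue along $y=0$ is $(x)$.
All assertions follow.
\end{proof}

\subsection{Dependence on the parameters}

\begin{proposition}\label{prop:N}
\begin{enumerate}
\item
We have $N\cong\ker(\Br(E_a\times E_b)\to\Br(C\times E_b))$.
The group $N$ is generated by $(x,y)$ and $(x,y-1)$.
\item
If $E_a$ and $E_b$ are not isogenous, then $N\cong(\Z/2)^2$.
\item
The pairs $(a,b)$ with $N=0$ are dense in $\C^2$ in the Euclidean topology.
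\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $A:=E_a\times E_b$, $A':=C\times E_b$, and let $\pi:A'\to A$ be the double cover.
Choose a point over $x=1$ as the origin of $C$.
Then $-1$ acts on $\C(A')$ by fixing $\sqrt x$ and changing the signs of $\sqrt f$ and $\sqrt g$.
So $L(\sqrt x)$ is the function field of the Kummer surface of $A'$.
Theorem \ref{thm:SZ}, applied to $A$ and $A'$, gives the first assertion.

Consider the lattices
\[
\Lambda:=H^1(E_a,\Z)\otimes H^1(E_b,\Z),\qquad
\Lambda':=\pi_*\bigl(H^1(C,\Z)\otimes H^1(E_b,\Z)\bigr).
\]
The image of $H^1(C,\Z)$ in $H^1(E_a,\Z)$ is the subgroup of index two
orthogonal to the class $(x)\in H^1(E_a,\Z/2)$ of the cover.
The classes $(y)$ and $(y-1)$ form a basis of $H^1(E_b,\Z/2)$.
Therefore $\Lambda/\Lambda'\cong(\Z/2)^2$, and a basis of its dual group is given by
the pairings with
\begin{equation}\label{eq:basis}
(x)\otimes(y),\quad (x)\otimes(y-1)\ \in H^2(A,\Z/2).
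\end{equation}

Let $T\subset\Lambda$ be the transcendental lattice of $A$, and let $T'$ be that of $A'$.
The Kummer sequence and Poincar\'e duality give $\Br(A)=\Hom(T,\Q/\Z)$,
in such a way that the map $H^2(A,\Z/2)\to\Br(A)$ is the pairing with $T$.
The same holds for $A'$, and $\pi^*$ is dual to $\pi_*:T'\to T$.
As $\pi_*$ is an isomorphism of rational Hodge structures and $T'$ is primitive,
we have $\pi_*T'=T\cap\Lambda'$. It follows that
\begin{equation}\label{eq:N}
N\cong\Hom\bigl(T/(T\cap\Lambda'),\Q/\Z\bigr).
\end{equation}
This is a quotient of the dual group of $\Lambda/\Lambda'$.
So $N$ is generated by the images of \eqref{eq:basis}.
The classes $(x,y),(x,y-1)\in H^2(L)$ lie in $N^\circ$ and come from $K_0$,
hence lie in $N$ by Lemma \ref{lem:boundary}.
Their pull-backs to $A$ are the images of \eqref{eq:basis}.
This proves the second assertion.

(2) In this case $T=\Lambda$, and we apply \eqref{eq:N}.

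(3) The universal cover of $(\C\setminus\{0,1\})^2$ is the product $\mathfrak H^2$
of two upper half planes, which parametrizes the Hodge structures of $E_a$ and $E_b$.
Over it the lattices $\Lambda'\subset\Lambda$ are constant.
To a point of $\mathfrak H^2$ we attach the real plane
\[
\Pi:=(H^{2,0}(A)\oplus H^{0,2}(A))\cap\Lambda_\R .
\]
The only lines of decomposable tensors in $\Pi_\C$ are $H^{2,0}(A)$ and $H^{0,2}(A)$.
Hence we obtain a continuous injection from $\mathfrak H^2$
to the Grassmannian of planes in $\Lambda_\R\cong\R^4$.
It is an open map, since both manifolds have real dimension four.
If $\Pi$ is defined over $\Q$, then $T=\Pi\cap\Lambda$.
By \eqref{eq:N}, it suffices to show that
the rational planes $\Pi$ with $\Pi\cap\Lambda\subset\Lambda'$ are dense in the Grassmannian.

Choose $e_1,e_2\in\Lambda'$ which form a basis of $\Lambda'/2\Lambda$.
The planes $\Pi$ spanned by vectors $v_1\in e_1+2\Lambda$ and $v_2\in e_2+2\Lambda$ are dense.
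Since $v_1$ and $v_2$ are independent modulo $2\Lambda$,
the subgroup $\Z v_1+\Z v_2\subset\Lambda'$ has odd index in $\Pi\cap\Lambda$.
As $\Lambda/\Lambda'$ is a $2$-group, we get $\Pi\cap\Lambda\subset\Lambda'$.
\end{proof}

\section{Unramified cohomology of the conic bundle}\label{sect:conic}

We keep Setting \ref{set:kummer} and add the following.

\begin{setting}\label{set:conic}
Fix $t\in\C\setminus\{0,1\}$, and put
\[
K:=K_0(z),\qquad F:=z^2-d,\qquad F':=z^2-td,\qquad \alpha:=(x,FF')\in H^2(K).
\]
Let $Q$ be the conic over $K$ with class $\alpha$, and let $X:=X_{a,b,t}$,
so that $\C(X)=K(Q)$.
We write $\partial_F$ and $\partial_{F'}$ for the residue maps at
the closed points of $\A^1_{K_0}$ defined by $F$ and $F'$.
Both residue fields are identified with $L$, by $z=\sqrt d$ and $z=\sqrt t\sqrt d$ respectively.
\end{setting}

Note that
\begin{equation}\label{eq:unirat}
\C(X)(\sqrt x)=\C(\sqrt x,\ y,\ z,\ u_0+\sqrt x\,u_1).
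\end{equation}
In particular, $X$ is unirational.
Since $K_0$ has cohomological dimension two, (R4) shows that
\begin{equation}\label{eq:unique}
\text{a class in $H^3(K)$ is determined by its residues on $\A^1_{K_0}$.}
\end{equation}

\subsection{Construction of unramified classes}

\begin{lemma}\label{lem:unram}
Let $M\supset K$ be a function field over $\C$ in which $d$ is not a square.
Let $\gamma_0\in H^2(K_0)$ be a class whose restriction $\gamma$ to $L$ lies in $\Br(D)$.
If $\gamma_0\cup(FF')=0$ in $H^3(M)$, then $\gamma_0\cup(F)\in H^3_\ur(M)$.
\end{lemma}
\begin{proof}
Let $\nu$ be a valuation of $M$.
Suppose first that $\nu$ is trivial on $K_0$.
If $\nu(z)<0$, then $\nu(F)$ is even.
Otherwise $\nu(F),\nu(F')\geq 0$, and one of them is zero because $F-F'=(t-1)d$ is a unit.
As $\gamma_0\cup(F)=\gamma_0\cup(F')$ in $H^3(M)$, the residue vanishes by (R1).

Suppose now that $\nu$ is non-trivial on $K_0$.
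The projection formula gives
\[
\gamma_0\cup(F)=\cores_{M(\sqrt d)/M}\bigl(\gamma\cup(z-\sqrt d)\bigr).
\]
Let $\nu'$ be an extension of $\nu$ to $M(\sqrt d)$.
Its centre on $D$ is a point $P$ of dimension at most one.
The class $\gamma$ extends to the valuation ring of $\nu'$,
and $\gamma(\nu')$ comes from $\Br(\C(P))$, which is zero by Tsen's theorem.
We conclude by (R1) and (R2).
\end{proof}

By Proposition \ref{prop:N} (1), any $\gamma\in N$ can be written as
\begin{equation}\label{eq:h}
\gamma=(x,h),\qquad h\in\{1,\ y,\ y-1,\ y(y-1)\}.
\end{equation}
The only residue of $(x,h,F)\in H^3(K)$ on $\A^1_{K_0}$ is $\gamma$, at the point $F$.
By \eqref{eq:unique}, this class depends only on $\gamma$, and does so additively.
Since $(x,h,FF')=\alpha\cup(h)$ vanishes in $H^3(\C(X))$,
Lemma \ref{lem:unram} yields a homomorphism
\[
\Phi:N\longrightarrow H^3_\ur(X),\qquad \Phi(\gamma):=(x,h,F)=(x,h,F').
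\]

\subsection{Surjectivity}

\begin{proposition}\label{prop:surj}
The map $\Phi$ is surjective.
\end{proposition}
\begin{proof}
Let $\theta\in H^3_\ur(X)$.
By Theorem \ref{thm:quadrics} (2), it is the image of a class $\beta\in H^3(K,\Q/\Z(2))$.
The field \eqref{eq:unirat} is rational over $\C$, so $\theta$ vanishes over it.
This field is also purely transcendental over $K(\sqrt x)$.
Hence $\beta$ vanishes over $K(\sqrt x)$.
It follows that $2\beta=0$, that is, $\beta\in H^3(K)$.
These properties of $\beta$ are preserved if we add $\alpha\cup(p)$ with $p\in K^\times$.
We use this freedom to normalize the residues.

Let $\nu$ be a valuation of $K$ such that $\nu(x)$ and $\nu(FF')$ are even.
Then $Q$ has smooth reduction at $\nu$,
and $\nu$ extends to $\C(X)$ with ramification index one,
the residue field being the function field of the reduced conic.
Since $\theta$ is unramified, (R2) and Theorem \ref{thm:quadrics} (1) give
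\begin{equation}\label{eq:good}
\partial_\nu\beta\in\{0,\alpha(\nu)\}.
\end{equation}
This applies to the valuation defined by
any irreducible $p\in\C[x,y,z]$ which does not divide $dFF'$.
For each of the finitely many such $p$ at which $\beta$ has a non-zero residue,
we add $\alpha\cup(p)$ to $\beta$.
By (R1), we may thus assume that
$\beta$ has no residue along any prime divisor of $\A^3$ outside $\{dFF'=0\}$.

Put $\gamma:=\partial_F\beta$ and $\gamma':=\partial_{F'}\beta$.
Both classes are split by $L(\sqrt x)$, by (R2).
In $\A^3\setminus\{d=0\}$ the surfaces $F=0$ and $F'=0$ are two disjoint copies of $D^\circ$.
So (R3) shows that $\gamma,\gamma'\in N^\circ$.
At the point $z=\infty$ of $\P^1_{K_0}$, the function $FF'/z^4$ takes the value $1$.
Hence the residue of $\beta$ at this point is zero by \eqref{eq:good}.
Now (R4) gives $\cores_{L/K_0}(\gamma+\gamma')=0$.
By Lemma \ref{lem:boundary}, the classes $\gamma$ and $\gamma'$ lie in the same coset of $N$.

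The class $\alpha\cup(z)$ has residue $(x,\sqrt d)$ at both $F$ and $F'$.
Its residue at $z=0$ is $(x,td^2)=0$, and it has no other residue on $\A^1_{K_0}$.
After adding it to $\beta$ if necessary, we have $\gamma,\gamma'\in N$,
again by Lemma \ref{lem:boundary}.
Write $\gamma=(x,h)$ and $\gamma'=(x,h')$ as in \eqref{eq:h}.
Then \eqref{eq:unique} shows that
\[
\beta=(x,h,F)+(x,h',F').
\]
Therefore $\theta=\Phi(\gamma+\gamma')$.
\end{proof}

\subsection{Injectivity}

Following \cite{Sch}, we specialize to a split conic, which here occurs at $t=1$.

\begin{proposition}\label{prop:inj}
If $t$ is transcendental over $\Q(a,b)$, then $\Phi$ is injective.
\end{proposition}
\begin{proof}
Let $k\subset\C$ be the algebraic closure of $\Q(a,b)$,
and let $k_1\subset\C$ be that of $k(t)$.
Take $\gamma=(x,h)$ as in \eqref{eq:h} with $\Phi(\gamma)=0$,
and regard $\beta:=(x,h,F)$ as an element of $H^3(k(x,y,z))$.
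It suffices to show $\beta=0$, because $\gamma$ is a residue of its image in $H^3(K)$.

The conic $Q$ is defined over $k(t)(x,y,z)$.
An extension of algebraically closed ground fields
induces an injection on the Galois cohomology of function fields.
Hence $\beta$ vanishes over $k_1(x,y,z)(Q)$,
and so over $k'(x,y,z)(Q)$ for some finite extension $k'$ of $k(t)$.
Choose a $k$-embedding $k'\subset k((\varpi))$ with $t=1+\varpi^e$ for some $e\geq 1$.
It extends to an embedding
\[
k'(x,y,z)\subset\widehat K:=k(x,y,z)((\varpi)).
\]
We have $FF'\equiv F^2 \pmod\varpi$, so $FF'$ is a square in $\widehat K$.
Thus $\widehat K(Q)$ is purely transcendental over $\widehat K$,
and $\beta$ vanishes in $H^3(\widehat K)$.
By (R1) we obtain $\beta=\partial_\varpi(\beta\cup(\varpi))=0$.
\end{proof}

\section{A model with cohomology of Tate type}\label{sect:model}

We keep Settings \ref{set:kummer} and \ref{set:conic}.
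The aim of this section is the following.

\begin{proposition}\label{prop:tate}
The field $\C(X)$ has a smooth projective model whose rational cohomology is of Tate type.
\end{proposition}

\subsection{The fourfold as a quotient}

The extension $\C(X)(\sqrt x,\sqrt f,\sqrt g)$ of $\C(X)$
is Galois with group $G=\{\pm1\}^3$,
where $(\epsilon_1,\epsilon_2,\epsilon_3)$ multiplies
the three square roots by $\epsilon_1,\epsilon_2,\epsilon_3$.
In this field put
\[
s:=\frac{z}{\sqrt f\sqrt g},\qquad
w:=\frac{u_0+\sqrt x\,u_1}{d},\qquad
w':=\frac{u_0-\sqrt x\,u_1}{d}.
\]
Equation \eqref{eq:X} becomes
\begin{equation}\label{eq:R}
ww'=(s^2-1)(s^2-t).
\end{equation}
Let $R\to\P^1$ be the smooth projective conic bundle surface
obtained by taking the closure of \eqref{eq:R} in $\A^1\times\P^2$,
and using the coordinates $1/s$, $w/s^2$, $w'/s^2$ near $s=\infty$.
Its fibres $R_0$ and $R_\infty$ over $s=0,\infty$ are smooth conics.
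Then $X$ is birational to $Y/G$, where
\[
Y:=C\times E_b\times R .
\]
The group $G$ acts on each factor.
On $R$, an element sends $s$ to $\epsilon_2\epsilon_3s$,
and it exchanges $w$ and $w'$ or fixes them according as $\epsilon_1=-1$ or $1$.
We single out three generators of $G$.
\begin{itemize}
\item
$\tau=(-1,1,1)$ acts on $C$ by a non-trivial translation, and trivially on $E_b$.
Its fixed locus on $R$ is the genus one curve $\Gamma: w^2=(s^2-1)(s^2-t)$.
The quotient $R/\tau$ is a $\P^1$-bundle over $\P^1$, with fibre coordinate $w+w'$.
\item
$\iota=(1,1,-1)$ acts trivially on $C$, and by $-1$ on $E_b$.
It fixes $R_0\cup R_\infty$ pointwise, and $\Gamma/\iota$ has genus zero.
\item
$\sigma=(1,-1,-1)$ acts by $-1$ on $C$ and on $E_b$, and trivially on $R$.
\end{itemize}

\subsection{Fixed loci}

\begin{proof}[Proof of Proposition \ref{prop:tate}]
All cohomology groups in this proof have rational coefficients.
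By Lemma \ref{lem:quotient} below,
it suffices to show that $H^*(Y^H)^G$ is of Tate type for every subgroup $H\subset G$.

Suppose $H=1$. Since $\tau$ acts trivially on $H^*(C\times E_b)$,
we have $H^*(Y)^\tau=H^*(C\times E_b)\otimes H^*(R/\tau)$.
The group $G$ acts trivially on $H^*(R/\tau)$,
as it preserves the fibre class and the canonical class.
Moreover $(C\times E_b)/G=\P^1\times\P^1$. Thus
\[
H^*(Y)^G=H^*(\P^1\times\P^1)\otimes H^*(R/\tau),
\]
which is of Tate type.

Suppose $H\neq1$. We may assume $\tau\notin H$, for otherwise $Y^H$ is empty.
We have $Y^H=C^H\times E_b^H\times R^H$,
and $H$ cannot act trivially on both curves.
If some element of $H$ sends $s$ to $-s$, then $R^H\subset R_0\cup R_\infty$.
Otherwise $R^H$ is $R$ or $\Gamma$.
In particular $H^*(R^H)$ is of Tate type unless $R^H=\Gamma$.
There are three cases.

(a) $C^H=C$. Then $H=\langle\iota\rangle$, $E_b^H=E_b[2]$ and $R^H=R_0\cup R_\infty$.
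The only K\"unneth component which is not of Tate type is
$H^1(C)\otimes H^0(E_b[2])\otimes H^*(R^H)$, and $\sigma$ acts on it by $-1$.

(b) $E_b^H=E_b$. Then $H$ is generated by $(1,-1,1)$ or by $(-1,-1,1)$.
So $C^H$ is finite and $R^H\subset R_0\cup R_\infty$.
The component to consider is
$H^0(C^H)\otimes H^1(E_b)\otimes H^*(R^H)$, and $\iota$ acts on it by $-1$.

(c) $C^H$ is finite and $E_b^H=E_b[2]$. We may assume $R^H=\Gamma$.
The component to consider is
$H^0(C^H)\otimes H^0(E_b[2])\otimes H^1(\Gamma)$, and $\iota$ acts on it by $-1$.

In each case the component has no non-zero $G$-invariant element, as required.
\end{proof}

\section{Main results}\label{sect:main}

\subsection{The unramified cohomology group}

\begin{theorem}\label{thm:formula}
For all $a,b,t\in\C\setminus\{0,1\}$ there is a surjective homomorphism
\[
\ker\bigl(\Br(E_a\times E_b)\to\Br(C\times E_b)\bigr)
\longrightarrow H^3_\ur(X_{a,b,t}),
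\]
which is bijective if $t$ is transcendental over $\Q(a,b)$.
\end{theorem}
\begin{proof}
Combine Propositions \ref{prop:N} (1), \ref{prop:surj} and \ref{prop:inj}.
\end{proof}

\subsection{Failure of deformation invariance}

\begin{theorem}\label{thm:family}
Let $n\geq4$. There are a smooth connected complex variety $S$
and a smooth projective morphism $\cX\to S$
whose fibres are unirational $n$-folds with rational cohomology of Tate type,
such that $Z^4(X_s)\cong H^3_\ur(X_s)$ is isomorphic to $(\Z/2)^2$ for very general $s$,
and is zero on a Euclidean dense subset of $S(\C)$.
\end{theorem}
\begin{proof}
Taking the product with $\P^{n-4}$ reduces us to the case $n=4$,
in view of Theorem \ref{thm:CTV}.
Let $B:=(\A^1\setminus\{0,1\})^3$, with coordinates $a,b,t$.
An algebraic closure of $\C(B)$ is isomorphic to $\C$ as an abstract field.
Hence, by Proposition \ref{prop:tate}, the geometric generic fibre of \eqref{eq:X}
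has a smooth projective model with $H^q(\Omega^p)=0$ for $p\neq q$.
We descend it to a finite extension of $\C(B)$ and spread it out.
After shrinking, we obtain an \'etale map $S\to B$ with $S$ connected,
and a smooth projective morphism $\cX\to S$
whose fibre at any point above $(a,b,t)$ is birational to $X_{a,b,t}$.
All fibres are unirational by \eqref{eq:unirat},
and they have the same Hodge numbers as the generic fibre.

If $a,b,t\in\C$ are algebraically independent over $\Q$,
then $E_a$ and $E_b$ are not isogenous.
Theorem \ref{thm:formula} and Proposition \ref{prop:N} (2) then give
$H^3_\ur(X_{a,b,t})\cong(\Z/2)^2$.
By Theorem \ref{thm:formula} and Proposition \ref{prop:N} (3),
we have $H^3_\ur(X_{a,b,t})=0$ on a Euclidean dense subset of $B(\C)$.
Its inverse image is dense in $S(\C)$, because $S(\C)\to B(\C)$ is open.
Theorem \ref{thm:CTV} translates both statements to $Z^4$.
\end{proof}

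\begin{remark}
Let $s$ be very general and let $\xi\in H^4(X_s,\Z)$ be a non-algebraic class.
Transport $\xi$ over a small ball around $s$.
It remains a Hodge class on every fibre, and it is algebraic on a dense set of fibres.
This is the failure of the variational integral Hodge conjecture
mentioned in the introduction.
\end{remark}

\subsection{Sixfolds with rational deformations}

Let $W_{a,b,t}$ be a smooth projective model of the hypersurface in $\A^7$ given by
\begin{equation}\label{eq:W}
u_0^2-xu_1^2-yu_2^2+xyu_3^2=(z^2-d)(z^2-td).
\end{equation}
Regarded as a quadric over $K$, it has a point over the rational field $K(\sqrt x)$.
So $W_{a,b,t}$ is unirational.

\begin{theorem}\label{thm:sixfold}
Let $a,b,t\in\C\setminus\{0,1\}$ and put $\gamma:=(x,y)\in N$.
\begin{enumerate}
\item
If $\gamma=0$, then $W_{a,b,t}$ is rational.
\item
If $\gamma\neq0$, then $Z^4(W_{a,b,t})\neq0$.
\end{enumerate}
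Consequently there is a smooth projective family of unirational sixfolds
over a smooth connected base, with a Euclidean dense set of rational fibres,
whose very general fibre has $Z^4\neq0$.
\end{theorem}
\begin{proof}
(1) The left side of \eqref{eq:W} is the reduced norm of the quaternion algebra $(x,y)$ over $K$.
If $\gamma=0$, this algebra is split by $K(\sqrt d)$.
The elements $F$ and $F'$ are norms from $K(\sqrt d)$, hence are reduced norms,
and so is their product.
The quadric \eqref{eq:W} therefore has a $K$-point and is rational over $K=\C(x,y,z)$.

(2) Put $M:=\C(W_{a,b,t})$.
By Theorem \ref{thm:quadrics} (3), the kernel of $H^3(K)\to H^3(M)$ is $\{0,(x,y,FF')\}$.
In particular $(x,y,F)$ is unramified over $M$, by Lemma \ref{lem:unram}.
In $H^3(K)$ its residues at $F$ and $F'$ are $\gamma$ and $0$,
whereas each element of the kernel has equal residues at these two points.
So $H^3_\ur(M)\neq0$, and we apply Theorem \ref{thm:CTV}.

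For the last assertion, we spread out a smooth projective model
of the generic fibre of \eqref{eq:W} over a dense open subset of $B$.
By Proposition \ref{prop:N}, we have $\gamma\neq0$ when $E_a$ and $E_b$ are not isogenous,
and $\gamma=0$ on a dense set.
\end{proof}

We do not know whether any of the fourfolds $X_{a,b,t}$ is rational.
This leads to the following question.

\begin{problem}
Can a smooth projective deformation of a rational fourfold
violate the integral Hodge conjecture in degree four?
\end{problem}

\section{Appendix: quotients by commuting involutions}\label{sect:appendix}

We prove the lemma that was used in \S\ref{sect:model}.
Cohomology has rational coefficients.

\begin{lemma}\label{lem:quotient}
Let $G$ be an elementary abelian $2$-group
acting faithfully on a connected smooth projective complex variety $Y$.
Assume that
\begin{equation}\label{eq:hyp}
H^*(Y^H)^G\ \text{is of Tate type for every subgroup}\ H\subset G.
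\end{equation}
Then $Y/G$ is birational to a smooth projective variety whose cohomology is of Tate type.
\end{lemma}
\begin{proof}
We use induction on $|G|$, the case $G=1$ being trivial.
Take $\rho\in G\setminus\{1\}$, and let $\widetilde Y$ be the blow-up of $Y$
along the smooth $G$-stable subvariety $Z:=Y^\rho$.

We first check that $\widetilde Y$ satisfies \eqref{eq:hyp}.
Let $H\subset G$.
The restriction to $Z^H=Y^{\langle H,\rho\rangle}$ of the normal bundle of $Z$
is a sum of $H$-eigenbundles $\mathcal N_\chi$.
These are $G$-equivariant because $G$ is abelian.
The fixed locus $\widetilde Y^H$ is the disjoint union of
the projective bundles $\P(\mathcal N_\chi)$ for $\chi\neq1$ and
the strict transform of $Y^H$.
The latter is obtained from $Y^H$ by discarding the components contained in $Z$
and blowing up the others along $Z^H$.
We apply the projective bundle and blow-up formulas, which are $G$-equivariant.
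They show that $H^*(\widetilde Y^H)^G$ is a sum of Tate twists
of direct summands of $H^*(Y^H)^G$ and $H^*(Z^H)^G$.
So it is of Tate type.

The fixed locus of $\rho$ on $\widetilde Y$ is a divisor, possibly empty.
Hence $Y':=\widetilde Y/\rho$ is smooth and projective,
and $G':=G/\langle\rho\rangle$ acts faithfully on it.
Let $H'=H/\langle\rho\rangle$ be a subgroup of $G'$.
A point of $\widetilde Y$ maps into $(Y')^{H'}$ if and only if
its stabilizer in $H$ surjects onto $H'$.
This holds if and only if it is fixed by some complement $H_1$ of $\langle\rho\rangle$ in $H$.
We thus have a surjective $G$-equivariant morphism of smooth projective schemes
\[
\coprod_{H_1}\widetilde Y^{H_1}\longrightarrow (Y')^{H'} .
\]
Pull-back along such a morphism is injective on rational cohomology.
Therefore $H^*((Y')^{H'})^{G'}$ embeds in $\bigoplus_{H_1}H^*(\widetilde Y^{H_1})^G$,
and $(Y',G')$ satisfies \eqref{eq:hyp}.
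Since $Y'/G'$ is birational to $Y/G$, the induction hypothesis finishes the proof.
\end{proof}

\end{document}
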